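\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cc}[1]{\mathsf{#1}}
\renewcommand{\P}{\cc{P}}
\newcommand{\NP}{\cc{NP}}
\newcommand{\ONP}{\cc{ONP}}
\newcommand{\MA}{\cc{MA}}
\newcommand{\OMA}{\cc{OMA}}
\newcommand{\OMAT}{\cc{OMATIME}}
\newcommand{\coRP}{\cc{coRP}}
\newcommand{\Ot}{\cc{O_2P}}
\newcommand{\OL}{\cc{OL_2P}}
\newcommand{\SIZE}{\cc{SIZE}}
\newcommand{\Ppoly}{\cc{P/poly}}
\newcommand{\Next}{\cc{Next}}
\newcommand{\Red}{\cc{Red}}
\newcommand{\Test}{\cc{Test}}
\newcommand{\Eval}{\cc{Eval}}
\newcommand{\Dec}{\cc{Dec}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bit}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\poly}{poly}
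\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\enc}{enc}
\DeclareMathOperator{\rd}{read}
\DeclareMathOperator{\Syn}{Syn}
\DeclareMathOperator{\Tr}{Tr}

\title{Fixed-Polynomial Circuit Lower Bounds for\\ Oblivious Merlin--Arthur Protocols}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $\OMA$, the class of languages with a Merlin--Arthur protocol in which Merlin knows only the length of the input. Gajulapalli, Li and Volkovich proved fixed-polynomial circuit lower bounds for oblivious symmetric time $\Ot$, which has two competing provers. We prove them for its subclass $\OMA$, with no promise and no advice. In particular:
\begin{itemize}
\item For every $k$ we give an explicit language $L_k\in\OMA$ without circuits of size $O(n^k)$. It also lies in $\OL$, the subclass of $\Ot$ to which the bound was recently extended.
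\item Any superpolynomial time bound takes these protocols outside $\Ppoly$. This is optimal, since $\OMA\subseteq\Ppoly$.
\item $\OMA$ has a time hierarchy.
\item If $\coRP\subseteq\NP$, then $L_k$ is in $\ONP$, the oblivious version of $\NP$.
\end{itemize}
The proof combines certificates of unsatisfiability whose exact validity is a $\coRP$ language with an easy-witness argument that uses only instances of logarithmic description length.
\end{abstract}

\section{Introduction}

It is not known whether $\NP$ has linear-size circuits. One way to measure progress on this question is to ask for the smallest class that provably contains, for every $k$, a language outside $\SIZE[n^k]$. Kannan \cite{Kan82} proved such \emph{fixed-polynomial} lower bounds for $\cc{\Sigma_2P}$, and later work reached symmetric time $\cc{S_2P}$ \cite{Cai07}.

Gajulapalli, Li and Volkovich \cite{GLV} showed that the bound survives when the two provers of $\cc{S_2P}$ do not see the input. We show that one of these two provers can be replaced by coin tosses.

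\subsection{Background}

\subsubsection{Oblivious Complexity Classes}
A proof system is \emph{oblivious} if one honest message serves all inputs of a given length. The oblivious versions of $\NP$, $\MA$ and $\cc{S_2P}$ were studied in \cite{CR06,FSW09,GM15}. They satisfy
\[
\ONP\subseteq\OMA\subseteq\Ot\subseteq\Ppoly
\]
(see \cite{HV26a} for the middle inclusion). None of them contains $\NP$ unless the polynomial hierarchy collapses. So the usual case distinction on whether $\NP\subseteq\Ppoly$ gives no lower bound for them.

\subsubsection{Promises and Advice}
A Merlin--Arthur protocol defines a language only if Merlin's best acceptance probability is far from $1/2$ on \emph{every} input. Lower bound proofs typically have Merlin send a circuit for a hard function, which Arthur tests at random points. If the allowed size is just below the complexity of the function, a nearly correct circuit may pass with intermediate probability. A promise, or a bit of advice, is normally used to exclude such input lengths.

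\subsection{Previous Results}

The bound for $\Ot$ in \cite{GLV} rests on the algorithms for Range Avoidance of Chen, Hirahara and Ren \cite{CHR24} and Li \cite{Li24}. It extends to $\Ot\cap\cc{L_2P}$, where $\cc{L_2P}$ is the linear-ordering class of Korten and Pitassi \cite{KP24}. Hirsch, Volkovich and Williams \cite{HVW26} improved it to the oblivious class $\OL\subseteq\Ot\cap\cc{L_2P}$; see \cite{HV26b} for a recent account.

For Merlin--Arthur protocols, Santhanam \cite{San09} proved fixed-polynomial bounds with a promise or with one bit of advice. Murray and Williams \cite{MW18} gave a version with logarithmic advice that is hard in every polynomial range of lengths. At exponential time, Ren and Williams \cite{RW26} proved near-maximum bounds for $\cc{E}^{\cc{prMA}}/1$. Fortnow, Santhanam and Williams \cite{FSW09} transferred fixed-polynomial bounds from $\NP$ to $\ONP/1$, again at the price of an advice bit.

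\subsection{Our Results}

\begin{maintheorem}\label{thm:main}
For every integer $k\ge1$ there is an explicit language $L_k\in\OMA\cap\OL$ such that $L_k\notin\SIZE[n^k]$.
\end{maintheorem}

Here \emph{explicit} means that a verifier for $L_k$ and its time bound can be computed from $k$. We make three remarks.
\begin{enumerate}
\item The theorem strengthens the separations of \cite[Theorem 1]{GLV} and \cite{HVW26}. The protocol has perfect completeness. Arthur uses his coins only to test Merlin's message for membership in a $\coRP$ language, before he reads the input.

\item The theorem implies $\MA\not\subseteq\SIZE[n^k]$, but the known ways of making a hard language oblivious do not give the converse. The method of \cite{FSW09} costs advice. The method of \cite{GLV} places the hardness on the first $\poly(n)$ inputs of each length, and for $\MA$ this would require a $2^{\Omega(n)}$ lower bound for $\cc{MATIME}[2^{O(n)}]$.

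\item Our language is hard at infinitely many lengths. The construction of \cite{GLV} is hard at all large lengths and has a smaller running time. We do not match these two features.
\end{enumerate}

Explicitness lets us combine the languages $L_k$ into one.

\begin{maintheorem}\label{thm:super}
If $t(n)=n^{\omega(1)}$ is time constructible, then $\OMAT[t(n)]\not\subseteq\Ppoly$.
\end{maintheorem}

As in \cite{GLV}, a circuit lower bound for an oblivious class gives a time hierarchy.

\begin{maintheorem}\label{thm:hier}
For all rationals $1\le\alpha<\beta$, we have $\OMAT[n^\alpha]\subsetneq\OMAT[n^\beta]$.
\end{maintheorem}

Finally, reaching $\ONP$ requires only the derandomization of a language, rather than of a promise problem.

\begin{maintheorem}\label{thm:onp}
If $\coRP\subseteq\NP$, then $L_k\in\ONP$ for every $k$.
\end{maintheorem}

\subsection{Proof Overview}

\paragraph{Certificates without a promise.}
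We give a probabilistically checkable proof that a circuit $C$ is unsatisfiable. The verifier computes the gate values of $C$ itself, so the proof contains only the redundant part of their encoding. The proof must satisfy some consistency conditions. If these hold exactly, then the verifier's tests pass either everywhere or with probability noticeably below $1$.

Now suppose that the proof is described by a small circuit. Consistency is then the unsatisfiability of a new circuit, whose brute-force cost is at most half that of $C$. We repeat until brute force is feasible. The valid chains of circuits form a $\coRP$ language.

The encoding is a multiplicity code \cite{KSY14} restricted to few directions, combined with an expander code \cite{SS96}. Checksums across many computations come from Reingold, Rothblum and Rothblum \cite{RRR16}, and the role of multiplication in codes was isolated by Meir \cite{Meir13}. Ron-Zewi and Rothblum \cite{RR20} used high-rate codes for short proofs. The closest protocol we know is that of Williams and Xi \cite{WX26}, where Arthur also recomputes gate values and Merlin supplies only part of their encoding. It handles general $n$-input circuits in time $2^{(3/4+o(1))n}$.

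\paragraph{Hard solutions for short instances.}
Consider statements $\exists w\,\forall x\in\bit^h\colon\Phi(w,x)=0$, where $\Phi$ has a logarithmic description. Suppose that $\P\subseteq\SIZE[n^k]$, and that whenever some solution $w$ has a certificate, some compressible solution has one. We show by induction on $h$ that every such true statement has a compressible solution.

To do so we build a certificate one circuit at a time. The induction hypothesis compresses everything built so far, and $\P\subseteq\SIZE[n^k]$ then supplies the next circuit. (Applying this assumption to a compressed description is an idea from \cite{SW14}.) Each intermediate statement records only the \emph{number} of circuits built, so its description stays logarithmic. For large $h$ the statement ``$w$ is incompressible'' gives a contradiction.

\paragraph{An oblivious hard language.}
As in the easy-witness method \cite{IKW02,MW18}, an incompressible solution derandomizes a protocol in the style of Santhanam's. There are only polynomially many short instances, so Merlin can send a witness for each of them. An instance with a compressible solution could still let different witnesses prove different inputs. We prevent this by accepting \emph{all} inputs of such an instance when Merlin exhibits the compressible solution. A similar extra disjunct makes a query oblivious in \cite{HVW26}, as described in \cite{HV26b}.

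\section{Preliminaries}

\subsection{Complexity Classes}

\begin{definition}
A language $L$ is in $\OMAT[t(n)]$ if there is a probabilistic multitape verifier $V$ running in time $O(t(n))$ such that, for every $n$:
\begin{enumerate}
\item some $w_n$ satisfies $\Pr[V(x,w_n)=1]\ge2/3$ for all $x\in L\cap\bit^n$;
\item $\Pr[V(x,w)=1]\le1/3$ for all $x\in\bit^n\setminus L$ and all $w$.
\end{enumerate}
The class $\OMA$ is the union over polynomials $t$. Deterministic verifiers give $\ONP$.
\end{definition}

A language $L$ is in $\Ot$ if there is a polynomial-time predicate $V$ such that, for each $n$, there are polynomially long $y_n,z_n$ with the following property. For all $x\in\bit^n$ and all $y,z$, we have $V(x,y_n,z)=1$ if $x\in L$, and $V(x,y,z_n)=0$ if $x\notin L$. The class $\OL$ is needed only in Section~\ref{sec:ext}. Our protocols have the following special form.

\begin{definition}
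A language $L$ has a \emph{tested oblivious witness} if there are sets $W_n\subseteq\bit^{\poly(n)}$ and a polynomial-time predicate $\Dec$ such that:
\begin{enumerate}
\item each $W_n$ is nonempty, and $\{(1^n,w):w\in W_n\}\in\coRP$;
\item $\Dec(w,x)\le L(x)$ for all $w\in W_n$ and $x\in\bit^n$;
\item equality holds for all $x\in\bit^n$ when $w$ is the lexicographically last element of $W_n$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:classes}
If $L$ has a tested oblivious witness, then $L\in\OMA\cap\Ot$. If moreover $\coRP\subseteq\NP$, then $L\in\ONP$.
\end{lemma}
\begin{proof}
Merlin sends the last element of $W_n$. Arthur tests membership in $W_n$ and evaluates $\Dec$. After error reduction, a union bound gives one string of coins that rejects all $w\notin W_n$. This string serves as $z_n$ for $\Ot$. If $\coRP\subseteq\NP$, Merlin appends a proof of membership in $W_n$, which does not depend on $x$.
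\end{proof}

\subsection{Nonuniformity and Pseudorandomness}

Circuits consist of \emph{sources} (inputs and the constants $0,1$) and binary NAND gates. The class $\SIZE[n^k]$ contains the languages having circuits with $O(n^k)$ gates. We write $|C|$ for the number of nodes of $C$, including sources. If $C$ has $h$ inputs, its \emph{weight} is $\wt(C)=2^h|C|$. For a string $w$, let $\CC(w)$ be the least number of gates in a circuit whose truth table is $w$, padded with zeros to the next power of two.

We use two known results.

\begin{theorem}[Umans \cite{Uma03}]\label{thm:prg}
There are an integer $c_0$ and a polynomial-time algorithm that maps $(w,1^S)$ to a list of $S$-bit strings with the following property. If $\CC(w)\ge S^{c_0}$, then every circuit with at most $S$ nodes accepts a fraction of the list that is within $1/S$ of its acceptance probability.
\end{theorem}

\begin{theorem}[Trevisan and Vadhan {\cite[Lemma 4.1]{TV07}}]\label{thm:tv}
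There are a polynomial $\mu$ and polynomials $f_{\nu,i}$ over $\F_{2^\nu}$, for $0\le i\le\mu(\nu)$, with $\poly(\nu)$ variables and total degree $\poly(\nu)$, such that:
\begin{enumerate}
\item $f_{\nu,\mu(\nu)}$ is computable in time $\poly(\nu)$, and so is each other $f_{\nu,i}$ given an oracle for $f_{\nu,i+1}$;
\item for every $L\in\cc{PSPACE}$ there are polynomial-time maps $1^n\mapsto1^\nu$ and $x\mapsto x'$ with $L(x)=f_{\nu,0}(x')$ for all $x\in\bit^n$.
\end{enumerate}
\end{theorem}

\section{Two Codes}

In this section and the next, $N$ is a sufficiently large integer and $a,b\ge1$ are integer constants, to be fixed in Lemma~\ref{lem:halve}. Put
\[
r=N^a,\qquad s=4r,\qquad m=s+N,\qquad J=8m.
\]
Let $p$ be the least prime with $p\ge8JN$, so that $p=O(rN)$. Put $q=p^b$ and $B=q^2$. All these numbers are $\poly(N)$, so the fields below can be constructed by exhaustive search. Let $\F=\F_p$ and $G=\F^d$, where $3\le d\le N$. For $u\in\F$ let $v_u=(1,u,\dots,u^{d-1})\in G$.

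\subsection{Coherent Families}

A \emph{tuple} is a list $f=(f_u)_{u\in\F}$ of polynomials in $\F[t]$. It is \emph{coherent} if, for every $j<J$, the coefficient of $t^j$ in $f_u$ is given by a polynomial in $u$ of degree at most $j(d-1)$. Coherent tuples are closed under linear combinations and products, and they include the constant $1$.

A \emph{family} is a map $A$ from $G$ to tuples such that
\[
A(x+\zeta v_u)_u(t)=A(x)_u(t+\zeta)\qquad(x\in G,\ u,\zeta\in\F).
\]
Thus a family assigns one polynomial to each line in each direction $v_u$. It is \emph{coherent} if every $A(x)$ is coherent. For instance, any $f\in\F[X_1,\dots,X_d]$ gives the coherent family $A(x)_u=f(x+tv_u)$.

\begin{lemma}\label{lem:dist}
If $A$ is a nonzero coherent family of degree less than $2mp$, then $A(x)\ne0$ for at least half of all $x\in G$.
\end{lemma}
\begin{proof}
Let $X=\{x:A(x)\not\equiv0\bmod t^J\}$. A nonzero polynomial of degree less than $2mp=Jp/4$ vanishes to order $J$ at fewer than $p/4$ points. So $X$ contains at least $3/4$ of every line whose polynomial is nonzero. In particular $X$ is nonempty.

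If $x\in X$, then some coefficient of $A(x)_u$ is a nonzero polynomial in $u$ of degree at most $JN\le p/8$. Hence $A(x)_u\ne0$ for at least $7/8$ of all $u$. The random step $x\mapsto x+\zeta v_u$ therefore stays in $X$ with probability at least $21/32$.

The eigenvalue of this walk at a nonzero character $\xi$ is $\Pr_u[\langle\xi,v_u\rangle=0]\le d/p\le1/32$. So from a uniform point of $X$ the walk stays in $X$ with probability at most $|X|/|G|+1/32$. It follows that $|X|/|G|\ge5/8$.
\end{proof}

A \emph{table of order $\ell$} is an arbitrary map $f$ from $G$ to tuples of degree less than $\ell$. By the Chinese remainder theorem on each line, there is a unique family $\widehat f$ of degree less than $\ell p$ with $\widehat f(x)\equiv f(x)\bmod t^\ell$ for all $x$. We call it the \emph{extension} of $f$. Extension is linear and commutes with translations of $G$. The value $\widehat f(x)$ is a fixed linear function of the values $f(x+\zeta v_u)$.

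We store data in the low-order coefficients. A \emph{block} is a function $\omega:[r]^2\to\F$, where $[r]=\{1,\dots,r\}\subseteq\F\setminus\{0\}$. Let $\Omega$ be the polynomial of degree less than $r$ in each variable such that $\alpha^r\Omega(\alpha,\beta)=\omega(\alpha,\beta)$ on $[r]^2$. Define linear maps from blocks to tuples and back by
\[
\enc(\omega)_u=t^r\Omega(t,u),\qquad \rd(f)(\alpha,\beta)=(f_\beta\bmod t^s)(\alpha).
\]
A product of two encodings has degree less than $s$. Hence, if $f\equiv\enc(\omega)$ and $f'\equiv\enc(\omega')$ modulo $t^s$, then
\begin{equation}\label{eq:nand}
\rd(f)=\omega,\qquad \rd(1-ff')=1-\omega\omega'.
\end{equation}

The next lemma says that arbitrary data can be completed to a coherent family of degree only slightly above $sp$.

\begin{lemma}\label{lem:interp}
There is a linear map $\Lambda$ that takes each block-valued function $\omega$ on $G$ to a coherent family of degree less than $mp$, such that:
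\begin{enumerate}
\item $(\Lambda\omega)(x)\equiv\enc(\omega(x))\bmod t^s$ for all $x$.
\item If $\omega(x)$ depends on just one given coordinate of $x$, then $(\Lambda\omega)(x)$ is computable in time $\poly(N)$ with oracle $\omega$.
\item There are functions $\Theta_2,\dots,\Theta_d$ on $G$, with values of $\poly(N)$ bits, such that each function after the first in the sequence $\omega,\Theta_2,\dots,\Theta_d,\Lambda\omega$ is uniformly computable in time $\poly(N)$ with an oracle for its predecessor.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $t^{r+i}u^j=t^{r+i-j}(tu)^j$, for every $z\in G$ we can write $\enc(\omega(z))_u=W_z(t,tu)$. Here $W_z=\sum_{i,j}W_{z,ij}Y_1^iY_2^j$ has degree less than $2r$ and depends linearly on $\omega(z)$.

For $i<s$, let $E_i(X)$ be the polynomial of degree less than $sp$ that equals $X^i$ modulo $X^s$ and is divisible by $(X-\zeta)^s$ for all $\zeta\ne0$. Expand it as $\sum_{n<s}E_{i,n}(X)(X^p-X)^n$ with $\deg E_{i,n}<p$. With a new variable $\tau$, put
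\begin{align*}
E_i(X,\tau)&=\sum_{n<s}E_{i,n}(X)(X^p-X)^n\tau^n,\\
F(X_1,\dots,X_d,\tau)&=\sum_{z\in G}\sum_{i,j}W_{z,ij}\,E_i(X_1-z_1,\tau)\,E_j(X_2-z_2,\tau)\prod_{l=3}^dE_0(X_l-z_l,\tau).
\end{align*}
The coefficient of $\tau^n$ in $F$ has degree at most $np+d(p-1)$, and it vanishes to order at least $n$ at every point of $G$. Let $f$ be the sum of these coefficients over $n<s$. Then $\deg f<mp$. For $x\in G$, modulo terms of degree at least $s$ in $Y$,
\[
f(x+Y)\equiv F(x+Y,1)\equiv W_x(Y_1,Y_2).
\]
So $(\Lambda\omega)(x)_u=f(x+tv_u)$ satisfies item 1.

For item 2, substitute $X=x+tv_u$ in $F$. If $W_z$ depends only on $z_l$, the sum over $z$ factors into a sum over $z_1,z_2,z_l$ and one sum for each other coordinate.

For item 3, work in $\F[t,\tau]/(\tau^s)$ and define
\begin{align*}
\Theta_2(x)_u&=\sum_{z_1,z_2}\sum_{i,j}W_{(z_1,z_2,x_3,\dots,x_d),ij}\,E_i(x_1-z_1+t,\tau)\,E_j(x_2-z_2+tu,\tau),\\
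\Theta_l(x)_u&=\sum_{\zeta\in\F}\Theta_{l-1}(x_1,\dots,x_{l-1},\zeta,x_{l+1},\dots,x_d)_u\;E_0(x_l-\zeta+tu^{l-1},\tau).
\end{align*}
All degrees in $t$ are less than $mp$, and $\Theta_d(x)_u=F(x+tv_u,\tau)\bmod\tau^s$.
\end{proof}

\subsection{Checksums}

Identify $[B]$ with $\F_q^2$. Following \cite{AGHP92}, for $\rho=(\lambda,\lambda')$ let $\gamma_\rho=(\Tr(\lambda'\lambda^i))_{0\le i<d}\in G$, where $\Tr$ is the trace to $\F$. The average of a nonzero character $\xi$ over the $\gamma_\rho$ is $\Pr_\lambda[\sum_i\xi_i\lambda^i=0]\le N/q$.

Put $e=2Nq$, and let $\theta$ generate $\F_{q^3}^*$. For $y\in\F^B$ define
\[
\Syn(y)=\Big(\sum_{\rho=1}^By_\rho\theta^{i\rho}\Big)_{1\le i\le e}\in\F_{q^3}^{\,e}\cong\F^{3be}.
\]
By the Vandermonde determinant, a nonzero $y$ with $\Syn(y)=0$ has more than $e$ nonzero entries. This remains true when the entries lie in an $\F$-vector space and $\Syn$ acts on each coordinate.

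For a list $V=(V_\rho)_{\rho\in[B]}$ of vector-valued functions on $G$, its \emph{checksum} is
\[
(HV)(x)=\Big(\Syn\big((V_\rho(x))_\rho\big),\ \Syn\big((V_\rho(x-\gamma_\rho))_\rho\big)\Big).
\]
This is a list of $M=6be$ functions, each a fixed linear combination of translates of the $V_\rho$. Therefore $H$ takes coherent families to coherent families. It commutes with extension, and with every linear map applied pointwise, such as $\enc$ and $\rd$.

\begin{lemma}\label{lem:check}
If $V\ne0$ and $HV=0$, then $V(x)\ne0$ for at least a $1/q$ fraction of all $x\in G$.
\end{lemma}
\begin{proof}
Consider the $B$-regular bipartite multigraph on two copies of $G$ in which edge $(x,\rho)$ joins $x$ to $x+\gamma_\rho$. Call this edge active if $V_\rho(x)\ne0$. Since $HV=0$, every endpoint of an active edge meets more than $e$ active edges. Let $\alpha,\beta>0$ be the densities of these endpoints on the two sides. The expander mixing lemma gives
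\[
\frac eB\max(\alpha,\beta)\le\alpha\beta+\frac Nq\sqrt{\alpha\beta}\le\max(\alpha,\beta)\Big(\min(\alpha,\beta)+\frac Nq\Big).
\]
As $e/B=2N/q$, both densities are at least $N/q$.
\end{proof}

\section{Certificates of Unsatisfiability}

A circuit $C$ with $h$ inputs is \emph{admissible} if $\wt(C)\le2^N$. It is \emph{narrow} if $2^h<p^3Br^2$. Satisfiability of a narrow circuit can be decided in time $\poly(N,|C|)$.

\subsection{One Step}

Let $C$ be admissible and not narrow. Choose $d$ so that $n_0=p^dBr^2$ satisfies $n_0\le2^h<pn_0$. Then $3\le d\le N$. Put $\kappa=\lceil2^h/n_0\rceil\le p$.

Define a circuit $\widetilde C$ on inputs $(x,\rho,\alpha,\beta)\in G\times[B]\times[r]^2$, with each coordinate of $x$ written separately in binary. It computes the rank $\iota\in\{0,\dots,n_0-1\}$ of its input and outputs $\bigvee_{0\le j<\kappa}C((\iota+jn_0)\bmod2^h)$. We take its output node to be a gate. Then $C$ is unsatisfiable if and only if $\widetilde C$ vanishes on $G\times[B]\times[r]^2$. Also $|\widetilde C|\le\kappa(|C|+O(N^3))$, so
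\begin{equation}\label{eq:weight}
|\widetilde C|\,p^dBr^2=O(N^3)\cdot\wt(C).
\end{equation}
For a node $g$ of $\widetilde C$, let $\omega^g_\rho(x)$ be the block whose $(\alpha,\beta)$ entry is the value of $g$ on $(x,\rho,\alpha,\beta)$. We omit $\rho$ to denote the list of all $B$ such objects, and we multiply lists entry by entry.

A \emph{proof} for $C$ gives three lists for every gate $g$ of $\widetilde C$:
\begin{itemize}
\item a list $R^g$ of $B$ tables of order $N$;
\item a list $Q^g$ of $M$ tables of order $N$;
\item a list $P^g$ of $M$ tables of order $2m$.
\end{itemize}
For a gate $g$, let $A^g$ be the list of extensions of the order-$m$ tables $\enc(\omega^g)+t^sR^g$. For a source $g$, let $A^g=\Lambda\omega^g$. In both cases $A^g(x)$ is computable in time $\poly(N,|C|)$ with oracle access to the proof. For sources this is Lemma~\ref{lem:interp}(2).

The proof is \emph{consistent} if the following hold for every gate $g$ and every $x\in G$.
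\begin{itemize}
\item[(C1)] $Q^g(x)=(HR^g)(x)$.
\item[(C2)] All tuples in $\widehat{P^g}(x)$ are coherent.
\item[(C3)] The extensions of the order-$m$ tables $\enc(\rd(P^g))+t^sQ^g$ have coherent values at $x$.
\end{itemize}
These conditions do not involve the values or the wiring of $\widetilde C$. The proof \emph{passes at $x$} if the following hold.
\begin{itemize}
\item[(T1)] For every gate $g$, all tuples in $A^g(x)$ are coherent.
\item[(T2)] For every gate $g$ with children $g',g''$, we have $\widehat{P^g}(x)=\big(H(1-A^{g'}A^{g''})\big)(x)$.
\item[(T3)] For the output gate $g$, we have $A^g(x)=0$.
\end{itemize}

The \emph{honest proof} is defined by
\[
\enc(\omega^g)+t^sR^g=\Lambda\omega^g\bmod t^m,\qquad Q^g=HR^g,\qquad P^g=H(1-\Lambda\omega^{g'}\cdot\Lambda\omega^{g''})\bmod t^{2m}.
\]

\begin{lemma}\label{lem:gap}
If $C$ is unsatisfiable, then the honest proof is consistent and passes everywhere. Conversely, if a consistent proof fails at less than a $1/q$ fraction of all points, then it passes everywhere and $C$ is unsatisfiable.
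\end{lemma}
\begin{proof}
We start with an observation about any proof. Suppose that (C1) and (T2) hold everywhere for a gate $g$. By \eqref{eq:nand}, $\rd(P^g)=H(1-\omega^{g'}\omega^{g''})=H\omega^g$. Hence
\[
\enc(\rd(P^g))+t^sQ^g=H\big(\enc(\omega^g)+t^sR^g\big).
\]
So the extensions in (C3) are exactly $HA^g$.

For the honest proof, uniqueness of extensions gives $A^g=\Lambda\omega^g$ and $\widehat{P^g}=H(1-A^{g'}A^{g''})$. This yields (T1), (T2) and (C2). Condition (C1) holds by definition, and (C3) follows from the observation. If $C$ is unsatisfiable, then (T3) holds because $\Lambda0=0$.

For the converse, we show by induction along the circuit that all families in $A^g$ are coherent. This is true for sources. Let $g$ be a gate, and assume it for $g'$ and $g''$. By (C2), the list $\widehat{P^g}-H(1-A^{g'}A^{g''})$ consists of coherent families of degree less than $2mp$. They vanish at more than half of all points, so they are zero by Lemma~\ref{lem:dist}. Thus (T2) holds everywhere for $g$. By the observation and (C3), the families in $HA^g$ are coherent.

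Let $V_\rho(x)$ be the class of $A^g_\rho(x)$ in the vector space of tuples modulo coherent tuples. We have just shown that $HV=0$. By (T1), $V$ is nonzero at less than a $1/q$ fraction of all points. So $V=0$ by Lemma~\ref{lem:check}, which completes the induction.

Finally, for the output gate $g$, (T3) and Lemma~\ref{lem:dist} give $A^g=0$. Hence $\omega^g=\rd(A^g)=0$.
\end{proof}

We store a proof as a truth table. Each field element takes $\lceil\log p\rceil$ bits, read modulo $p$. An address consists of the rank of the pair $(g,x)$, written with $h'=\lceil\log(|\widetilde C|p^d)\rceil$ bits, followed by $O(\log N)$ further bits. Sources are numbered before gates. In this way every circuit $D$ with the right number of inputs \emph{describes} a proof. By \eqref{eq:weight}, $h'\le\log\wt(C)\le N$ for large $N$.

\begin{lemma}\label{lem:halve}
There are constants $a,b,N_1$ for which the following holds whenever $N\ge N_1$. Given $C$ as above and such a $D$ with $|D|\le N$, one can construct in time $\poly(N,|C|)$ a circuit $\Red(C,D)$ such that:
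\begin{enumerate}
\item $\Red(C,D)$ is unsatisfiable if and only if $D$ describes a consistent proof;
\item $|\Red(C,D)|\le\poly(N)$ and $\wt(\Red(C,D))\le\wt(C)/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The circuit has $h'$ inputs. It accepts the rank of $(g,x)$ if $g$ is a gate and one of (C1)--(C3) fails at $(g,x)$. It rejects all other inputs.

In the following estimates, all exponents are independent of $a$ and $b$, provided that $N$ is large in terms of $a$ and $b$. Reading one field element at a fixed translate of $x$ takes $N^{O(1)}$ gates. These perform arithmetic on $O(N)$-bit numbers and run $\lceil\log p\rceil\le N$ copies of $D$. Note also that $M\le pq\le B$.

Condition (C1) reads $O(BpN)$ field elements and evaluates $\Syn$ on $2pN$ vectors. Computing $\Syn$ means evaluating a polynomial of degree at most $B$ at $e\le B$ fixed points. Fast multipoint evaluation \cite[Chapter 10]{GG13} does this with $B(\log B)^{O(1)}\le BN$ gates. Conditions (C2) and (C3) apply $2M$ fixed linear maps, each with $p^{O(1)}$ inputs and outputs. Hence, for an absolute integer $c_1$,
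\[
|\Red(C,D)|\le BpN^{c_1}+qp^{c_1}.
\]
Take $b=c_1$, so that the second term equals $B$, and take $a=c_1+5$. By \eqref{eq:weight} and $p=O(rN)$,
\[
\wt(\Red(C,D))\le2|\widetilde C|p^d\cdot2BpN^{c_1}=O\Big(\frac{pN^{c_1+3}}{r^2}\Big)\wt(C)=O\Big(\frac1N\Big)\wt(C).\qedhere
\]
\end{proof}

\subsection{Iterating the Step}

\begin{definition}
Let $N\ge N_1$ and let $C$ be admissible. An \emph{$N$-certificate} for $C$ is a possibly empty list $D_1,\dots,D_\ell$ of circuits with $|D_j|\le N$ that satisfies the following, where $C_0=C$ and $C_j=\Red(C_{j-1},D_j)$.
\begin{enumerate}
\item For $1\le j\le\ell$, the circuit $C_{j-1}$ is not narrow, and $D_j$ describes a proof for it that passes everywhere.
\item The circuit $C_\ell$ is narrow and unsatisfiable.
\end{enumerate}
\end{definition}

Since the weight halves at each step, all $C_j$ are admissible and $\ell\le N$.

\begin{theorem}\label{thm:cert}
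A circuit with an $N$-certificate is unsatisfiable. The language of all $(1^N,C,D_1,\dots,D_\ell)$ such that $D_1,\dots,D_\ell$ is an $N$-certificate for $C$ is in $\coRP$.
\end{theorem}
\begin{proof}
If $C_j$ is unsatisfiable, then $D_j$ describes a consistent proof. If this proof also passes everywhere, then $C_{j-1}$ is unsatisfiable by Lemma~\ref{lem:gap}. Downward induction gives the first claim.

For the second claim, check in deterministic polynomial time every requirement except that the proofs pass. Then test each proof at $q$ random points. A certificate is always accepted. Suppose that the deterministic checks succeed on a list that is not a certificate. Let $j$ be the largest index whose proof fails somewhere. By the induction above $C_j$ is unsatisfiable, so this proof is consistent. By Lemma~\ref{lem:gap} it fails on at least a $1/q$ fraction of all points. We therefore reject with probability more than $1/2$.
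\end{proof}

A certificate need not exist, since the honest proofs may have no small circuits. The next lemma breaks the search for one into steps. Each step asks only that a given polynomial-size circuit be shrunk to $N$ nodes.

\begin{lemma}\label{lem:next}
There are a constant $c_2$ and a polynomial-time algorithm $\Next$ with the following properties. Let $N\ge N_1$, and let $C$ be admissible with $h$ inputs and $|C|\le N$. Given $1^N$, $C$ and a list of circuits, $\Next$ either stops or outputs a circuit with at most $h+c_2\log N$ inputs.

Call a list $K_1,\dots,K_i$ \emph{faithful} for $C$ if each $K_j$ has at most $N$ nodes and computes the same function as $\Next(1^N,C,K_1,\dots,K_{j-1})$. If $C$ is unsatisfiable, then every faithful list has length at most $N^2$, and if $\Next$ stops on a faithful list then $C$ has an $N$-certificate.
\end{lemma}
\begin{proof}
The list is built in phases, starting from $C_0=C$. If $C_{j-1}$ is narrow, $\Next$ stops. Otherwise phase $j$ requests $d$ functions, where $d$ is the dimension chosen for $C_{j-1}$.

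The first $d-1$ requests are $\Theta_2,\dots,\Theta_d$ from Lemma~\ref{lem:interp}, each taken for all the $\omega^g_\rho$ at once. Their bits are addressed by the rank of $(g,x)$ and $O(\log N)$ further bits. The last request is the honest proof for $C_{j-1}$. Unused addresses hold zero. Let $D_j$ be the circuit supplied for the last request, and put $C_j=\Red(C_{j-1},D_j)$.

The first function of a phase is computable in time $\poly(N)$ from $C_{j-1}$. Each later one is computable in time $\poly(N)$ from $C_{j-1}$ and the preceding circuit of the list. So $\Next$ can write down a circuit for it. This circuit has at most $\log\wt(C)+O(\log N)=h+O(\log N)$ inputs. On malformed lists, $\Next$ stops.

There are at most $N$ phases, each with at most $N$ requests. In a faithful list every $D_j$ describes the honest proof. If $C$ is unsatisfiable, Lemma~\ref{lem:gap} shows inductively that every $C_j$ is unsatisfiable and that every proof passes everywhere. So when $\Next$ stops, the $D_j$ form a certificate.
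\end{proof}

\section{Lower Bounds \& Hierarchy Theorem}

Fix an integer $k\ge1$.

\subsection{Hard Solutions for Short Instances}

Fix a universal Turing machine with polynomial overhead. A \emph{system of width $h$} is a circuit $\Phi(w,x)$ whose second block of inputs has length $h$. A \emph{solution} is a string $w$ for which $\Phi_w=\Phi(w,\cdot)$ is unsatisfiable. A solution is \emph{$N$-certified} if $\Phi_w$ has an $N$-certificate.

A pair $(N,\sigma)$ with $N\ge N_1$ and $|\sigma|\le\log N$ \emph{specifies} the system that the program $\sigma$ prints within $N$ steps, if there is one. Such a system is called \emph{$N$-simple}. It has at most $N$ nodes, and it is also $N'$-simple for every $N'\ge N$.

\begin{lemma}\label{lem:systems}
There is an integer $c\ge3$, independent of $k$, with the following properties.
\begin{enumerate}
\item Let $N$ be large, let $\Phi$ be $N$-simple of width $h+1\le\sqrt N$, and let $i\le N^2$. There is an $N^c$-simple system $\Phi^{(i)}$ of width $h$ whose solutions are exactly the encodings of the lists $(w,K_1,\dots,K_i)$ such that $w$ solves $\Phi$ and $K_1,\dots,K_i$ is faithful for $\Phi_w$.
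\item For large $h$ there is a solvable $h^c$-simple system of width $h$ all of whose solutions satisfy $\CC(w)>\sqrt h$.
\end{enumerate}
\end{lemma}
\begin{proof}
For item 1, note that $\Phi_w$ is admissible. Encode each $K_j$ in a field of $O(N\log N)$ bits. The required property is a conjunction of at most $N^2+1$ statements. Each says that a $\poly(N)$-time predicate holds for all strings of at most $h+1+c_2\log N$ bits. Enumerating all but the first $h$ bits gives one $\poly(N)$-time predicate that must hold for all $x\in\bit^h$. A circuit for its negation can be printed in time $\poly(N)$ from $(\sigma,N,i)$, where $(N,\sigma)$ specifies $\Phi$. This triple has $O(\log N)$ bits.

For item 2, let $|w|=h+1$. Let the system output $1$ when $x$ is a padded description of a circuit on $\lceil\log(h+1)\rceil$ inputs whose truth table begins with $w$. At most $2^h$ strings $w$ are excluded, so a solution exists. Circuits with at most $\sqrt h$ gates have descriptions shorter than $h$ bits. The system can be printed in time $\poly(h)$ from $h$.
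\end{proof}

Put $\delta=1/(ck)$ and $\eps=\delta/c$. Call $(N,\sigma)$ a \emph{hard pair} if the system it specifies has an $N$-certified solution, and all its $N$-certified solutions satisfy $\CC(w)>N^\eps$.

We define a language $U_k\in\P$. An input of length $n$ is a padded encoding of $(N,\sigma,i,Z,z)$. Here $N\le n^{2k}$ and $i\le N^2$ are written in binary, $(N,\sigma)$ specifies a system $\Phi$, and $Z$ is a circuit. Read a list $(w,K_1,\dots,K_i)$ from the first $\poly(N)$ entries of the truth table of $Z$. Accept if $\Next(1^N,\Phi_w,K_1,\dots,K_i)$ is a circuit that accepts $z$. Reject all malformed inputs.

\begin{theorem}\label{thm:pairs}
If $U_k\in\SIZE[n^k]$, then there are infinitely many hard pairs.
\end{theorem}
\begin{proof}
Suppose not. Choose $N_0$ so that there is no hard pair with $N\ge N_0$ and so that the estimates below hold for $N\ge N_0$. These estimates are uniform in $h\le N^\delta$. We prove the following statement by induction on $h$.
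\begin{quote}
$(*_h)$ For every $N\ge N_0$ with $h\le N^\delta$, every solvable $N$-simple system of width $h$ has a solution with $\CC(w)\le N^\eps$.
\end{quote}
By the choice of $N_0$, it is enough each time to find an $N$-certified solution. For $h=0$ every solution is certified by the empty list.

Assume $(*_h)$. Let $\Phi$ be a solvable system of width $h+1\le N^\delta$, specified by $(N,\sigma)$. Let $i$ be the greatest length of a faithful list for $\Phi_w$, over all solutions $w$. By Lemma~\ref{lem:next}, $i\le N^2$. The system $\Phi^{(i)}$ is solvable, is $N^c$-simple, and has width $h$. By $(*_h)$ at $N^c$, it has a solution $(w,K_1,\dots,K_i)$ that is computed by a circuit $Z$ with at most $N^{c\eps}=N^\delta$ gates.

Suppose that $\Next$ does not stop on this list, and let $K$ be the circuit it outputs. For an input $z$ of $K$, the encoding of $(N,\sigma,i,Z,z)$ has $O(N^\delta\log N)$ bits. Since $\delta\le1/(3k)$, it can be padded to length $n=\lceil N^{1/(2k)}\rceil$. Take the circuit for $U_k$ at length $n$ and fix all its inputs except $z$. The result is equivalent to $K$ and has $O(n^k)=O(\sqrt N)$ nodes, which is at most $N$. Appending it gives a faithful list of length $i+1$, contrary to the choice of $i$.

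So $\Next$ stops, and $w$ is $N$-certified by Lemma~\ref{lem:next}. This proves $(*_{h+1})$.

Now take $N$ large and $h=\lfloor N^\delta\rfloor$. The system of Lemma~\ref{lem:systems}(2) is $N$-simple and solvable. All its solutions have $\CC(w)>\sqrt h>N^\eps$, which contradicts $(*_h)$.
\end{proof}

\subsection{Testable Hard Functions}

We have no control over where the hard pairs occur, so we need a hard function near every length. The next lemma is the argument of \cite{San09,MW18}, arranged so that the test does not depend on the input.

\begin{lemma}\label{lem:testable}
For every $n$ there are $\poly(n)$ functions $\varphi_{n,j}:\bit^{\ell(n,j)}\to\bit$, with $n\le\ell(n,j)\le\poly(n)$. The range of $j$ and the lengths $\ell(n,j)$ are computable in time $\poly(n)$. There are also probabilistic $\poly(n)$-time algorithms $\Test$ and $\Eval$, which take a string $\Gamma$ of length $\poly(n)$, such that:
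\begin{enumerate}
\item If $\Test(n,j,\Gamma)$ accepts with probability at least $1/3$, then for every $z$ we have $\Eval(n,j,\Gamma,z)=\varphi_{n,j}(z)$ with probability at least $2/3$.
\item For every large $n$ there are $j$ and $\Gamma$ such that $\Test(n,j,\Gamma)$ always accepts and $\varphi_{n,j}$ needs more than $\ell(n,j)^{k+1}$ gates.
\end{enumerate}
\end{lemma}
\begin{proof}
Given $(z,1^S)$, find the first $S^2$-bit string that is not a prefix of the truth table of any $|z|$-input circuit with at most $S$ gates. Output its bit at position $z$, or $0$ if there is no such bit. This defines a language in $\cc{PSPACE}$. Let $\varphi_{n,*}$ be its restriction to $|z|=n$ and $S=n^{k+1}$. By counting, $\varphi_{n,*}$ needs more than $n^{k+1}$ gates for large $n$.

Theorem~\ref{thm:tv} reduces $\varphi_{n,*}$ to $f_{\nu,0}$ for some $\nu\le\poly(n)$. Write $f_j=f_{\nu,j}$ and $\mu=\mu(\nu)$. For $0\le j\le\mu$, let $\varphi_{n,j}$ take a point and an index and return that bit of the value of $f_j$. Pad these functions to a common input length $\ell=\poly(n)$ with $\ell\ge n$. The string $\Gamma$ encodes circuits $\Gamma_j,\dots,\Gamma_\mu$, meant to compute $f_j,\dots,f_\mu$. The index $*$ uses the same strings and the same test as $j=0$.

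Let $\Delta=\poly(\nu)$ bound the degrees. Call $\Gamma_i$ \emph{close} if it differs from $f_i$ on at most a $1/(4(\Delta+1))$ fraction of all points. From a close $\Gamma_i$, interpolation along a random line computes $f_i$ at any point with probability at least $3/4$. Repetition makes the error exponentially small. (This needs $2^\nu>\Delta+1$. The finitely many other $\nu$ are handled by table lookup.) The algorithm $\Eval$ uses this self-correction.

For each $i$, the algorithm $\Test$ compares $\Gamma_i$ at $8(\Delta+1)$ random points with the value given by Theorem~\ref{thm:tv}(1). It answers oracle queries by self-correcting $\Gamma_{i+1}$. Correct circuits always pass. If some $\Gamma_i$ is not close, the largest such $i$ causes rejection with probability more than $2/3$. This proves item 1.

For item 2, let $j\le\mu$ be the largest index such that $\varphi_{n,j}$ needs more than $\ell^{k+1}$ gates. Then $f_{j+1},\dots,f_\mu$ have circuits of a fixed polynomial size, and by Theorem~\ref{thm:tv}(1) so does $f_j$. If there is no such index, then all the $f_i$ have such circuits and we take $j=*$. We choose the length of $\Gamma$ to accommodate these circuits.
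\end{proof}

\subsection{The Hard Language}

Let $S(n)\ge7$ be an increasing polynomial that bounds the number of nodes in circuits for $\Test$ and $\Eval$, viewed as functions of their coins. Let $\Test^w$ and $\Eval^w$ be the deterministic algorithms that take the majority over the list that Theorem~\ref{thm:prg} produces from $(w,1^{S(n)})$.

A \emph{header} is a quadruple $\eta=(n,j,N,\sigma)$ such that $j$ is an index from Lemma~\ref{lem:testable}, the pair $(N,\sigma)$ specifies a system $\Phi$, and
\[
S(n)^{c_0/\eps}\le N\le S(n+1)^{c_0/\eps}.
\]
A header has $O(\log n)$ bits. A \emph{witness} for $\eta$ has one of three types, and it \emph{decodes} to a function on $\bit^{\ell(n,j)}$.
\begin{description}
\item[Type 0.] The empty witness. It decodes to the constant $0$.
\item[Type 1.] A string $w$, an $N$-certificate for $\Phi_w$, and a string $\Gamma$ such that $\Test^w(n,j,\Gamma)$ accepts. It decodes to $z\mapsto\Eval^w(n,j,\Gamma,z)$.
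\item[Type 2.] A string $w$, an $N$-certificate for $\Phi_w$, and a circuit showing that $\CC(w)\le N^\eps$. It decodes to the constant $1$.
\end{description}
Witnesses have length $\poly(n)$. By Theorem~\ref{thm:cert}, being a witness is a $\coRP$ property.

\begin{lemma}\label{lem:top}
For every header $\eta$, all witnesses of the highest type that occurs decode to the same function $\psi_\eta$. Every witness decodes to a function that is pointwise at most $\psi_\eta$. If the highest type is $1$, then $\psi_\eta=\varphi_{n,j}$.
\end{lemma}
\begin{proof}
This is immediate if the highest type is $0$ or $2$. Suppose that it is $1$. Since there is no witness of type $2$, every witness of type $1$ has $\CC(w)>N^\eps\ge S(n)^{c_0}$. By Theorem~\ref{thm:prg}, $\Test(n,j,\Gamma)$ accepts with probability at least $1/2-1/7>1/3$. So for every $z$, the algorithm $\Eval$ is correct on at least a $2/3-1/7>1/2$ fraction of the list. Hence the witness decodes to $\varphi_{n,j}$.
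\end{proof}

The hard language is
\[
L_k=\{0y:y\in U_k\}\ \cup\ \{1\langle\eta\rangle z:\eta\text{ is a header and }\psi_\eta(z)=1\},
\]
where $\langle\eta\rangle$ is a prefix-free encoding of length $O(\log n)$.

\begin{theorem}\label{thm:lb}
The language $L_k$ has a tested oblivious witness, and $L_k\notin\SIZE[n^k]$.
\end{theorem}
\begin{proof}
Since $|z|\ge n$, an input of length $n'$ can involve only headers with $n\le n'$. There are $\poly(n')$ such headers. Let $W_{n'}$ consist of the concatenations of one witness for each of them. Each witness is written in a field of fixed length that begins with its type. The set $W_{n'}$ is nonempty, and membership in it is a $\coRP$ property. Its last element has the highest possible type in every field.

The predicate $\Dec$ decides $U_k$ directly. On $1\langle\eta\rangle z$ it decodes the field of $\eta$ at $z$, and it rejects malformed inputs. By Lemma~\ref{lem:top}, this is a tested oblivious witness.

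Suppose that $L_k\in\SIZE[n^k]$. Then $U_k\in\SIZE[n^k]$, so Theorem~\ref{thm:pairs} gives hard pairs $(N,\sigma)$ with $N$ arbitrarily large. For such a pair choose $n$ with $S(n)^{c_0/\eps}\le N\le S(n+1)^{c_0/\eps}$. Take $j$ and $\Gamma$ from Lemma~\ref{lem:testable}(2), and let $\eta=(n,j,N,\sigma)$.

Any certified solution, together with $\Gamma$, gives a witness of type $1$. There is none of type $2$, because the pair is hard. So $\psi_\eta=\varphi_{n,j}$. Write $\ell=\ell(n,j)$. Fixing the prefix $1\langle\eta\rangle$ in a circuit for $L_k$ gives a circuit for $\varphi_{n,j}$ with $O((\ell+\log n)^k)=O(\ell^k)$ gates. For large $n$ this is less than $\ell^{k+1}$, a contradiction.
\end{proof}

All constants and algorithms in the verifier are either absolute or computable from $k$. The threshold $N_0$ appears only in the analysis. Thus $L_k$ is explicit. Lemma~\ref{lem:classes} now gives $L_k\in\OMA\cap\Ot$, and it also gives Theorem~\ref{thm:onp}.

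\begin{proof}[Proof of Theorem~\ref{thm:super}]
Call $k$ \emph{available} at length $n$ if two conditions hold. First, the verifier for $L_k$ and a bound on its simulation time at length $n$ can be computed within $n$ steps. Second, this bound is at most $t(n)/n$. Every fixed $k$ is available at all large lengths.

Let $L$ contain the strings $1^k0x$ such that $x\in L_k$ and $k$ is available at length $|1^k0x|$. Merlin concatenates his messages for the at most $n$ relevant values of $k$, so $L\in\OMAT[t(n)]$. If $L\in\SIZE[n^k]$ for some $k$, then $L_k\in\SIZE[n^k]$, contrary to Theorem~\ref{thm:lb}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hier}]
We follow the argument of \cite{GLV}. Reducing the error and then fixing Merlin's message and Arthur's coins shows that $\OMAT[n^\alpha]\subseteq\SIZE[n^{\lceil\alpha\rceil+2}]$.

Suppose that $\OMAT[n^\beta]\subseteq\OMAT[n^\alpha]$. For a rational $\lambda\ge1$, pad inputs of length $n$ to length $\lceil n^\lambda\rceil$. This map on lengths is injective, so it preserves obliviousness. Hence $\OMAT[n^{\lambda\beta}]\subseteq\OMAT[n^{\lambda\alpha}]$. Taking $\lambda=(\beta/\alpha)^i$ for $i=0,1,\dots$ gives $\OMA\subseteq\OMAT[n^\alpha]$. This contradicts Theorem~\ref{thm:lb} for $k=\lceil\alpha\rceil+2$.
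\end{proof}

\section{Extension}\label{sec:ext}

It remains to place $L_k$ in $\OL$. In this class, inputs are decided with the help of the minimum of a polynomial-time linear order that depends only on the input length. We need only the following fact about it.

\begin{theorem}[Hirsch and Volkovich {\cite[Theorem 4(2)]{HV26b}}]\label{thm:hv}
Suppose that $L$ is decidable in polynomial time given a string that is computed from $1^n$ in polynomial time with a promise-$\MA$ oracle. Then $L\in\OL$.
\end{theorem}

\begin{corollary}\label{cor:ol}
Every language with a tested oblivious witness is in $\OL$.
\end{corollary}
\begin{proof}
The pairs $(1^n,y)$ such that $y$ is a prefix of an element of $W_n$ form a language in $\MA$. Prefix search with this oracle finds the last element of $W_n$, and $\Dec$ then decides the language. Now apply Theorem~\ref{thm:hv}.
\end{proof}

Theorem~\ref{thm:lb}, Lemma~\ref{lem:classes} and Corollary~\ref{cor:ol} together prove Theorem~\ref{thm:main}.

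\section{Open Problems}

\begin{itemize}
\item Can the hypothesis of Theorem~\ref{thm:onp} be removed? It would suffice to put the single language of Theorem~\ref{thm:cert} in $\NP$. Fixed-polynomial lower bounds for $\NP$ require non-algebrizing techniques \cite{AW09}.
\item Is there a language in $\OMA$ that is hard at all large lengths? The induction in Theorem~\ref{thm:pairs} moves from $N$ to $N^c$, so it gives only infinitely many.
\item Does the lower bound hold for $\OMA\cap\cc{coOMA}$? Our Merlin cannot prove that no witness of a higher type exists.
\item Is $\OMAT[n^{k+\eps}]\not\subseteq\SIZE[n^k]$ for every $\eps>0$?
\end{itemize}

\begin{thebibliography}{AGHP92}\small
\bibitem[AGHP92]{AGHP92} N. Alon, O. Goldreich, J. H{\aa}stad and R. Peralta. Simple constructions of almost $k$-wise independent random variables. \emph{Random Structures and Algorithms}, 1992.
\bibitem[AW09]{AW09} S. Aaronson and A. Wigderson. Algebrization: a new barrier in complexity theory. \emph{ACM Trans. Comput. Theory}, 2009.
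\bibitem[Cai07]{Cai07} J.-Y. Cai. $\mathrm{S}_2^p\subseteq\mathrm{ZPP}^{\mathrm{NP}}$. \emph{J. Comput. Syst. Sci.}, 2007.
\bibitem[CHR24]{CHR24} L. Chen, S. Hirahara and H. Ren. Symmetric exponential time requires near-maximum circuit size. \emph{STOC}, 2024.
\bibitem[CR06]{CR06} V. Chakaravarthy and S. Roy. Oblivious symmetric alternation. \emph{STACS}, 2006.
\bibitem[FSW09]{FSW09} L. Fortnow, R. Santhanam and R. Williams. Fixed-polynomial size circuit bounds. \emph{CCC}, 2009.
\bibitem[GG13]{GG13} J. von zur Gathen and J. Gerhard. \emph{Modern Computer Algebra}, third edition. Cambridge University Press, 2013.
\bibitem[GLV25]{GLV} K. Gajulapalli, Z. Li and I. Volkovich. Oblivious complexity classes revisited: lower bounds and hierarchies. arXiv:2510.15268, 2025. Conference version in \emph{FSTTCS}, 2024.
\bibitem[GM15]{GM15} O. Goldreich and O. Meir. Input-oblivious proof systems and a uniform complexity perspective on P/poly. \emph{ACM Trans. Comput. Theory}, 2015.
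\bibitem[HV26a]{HV26a} E. A. Hirsch and I. Volkovich. Upper and lower bounds for the linear ordering principle. \emph{STACS}, 2026. arXiv:2503.19188.
\bibitem[HV26b]{HV26b} E. A. Hirsch and I. Volkovich. The ultimate Karp--Lipton collapse. arXiv:2611.16096, 2026.
\bibitem[HVW26]{HVW26} E. A. Hirsch, I. Volkovich and R. Williams. Input-oblivious complexity classes in the second level of the polynomial hierarchy. 2026. Cited as described in \cite{HV26b}.
\bibitem[IKW02]{IKW02} R. Impagliazzo, V. Kabanets and A. Wigderson. In search of an easy witness: exponential time vs.\ probabilistic polynomial time. \emph{J. Comput. Syst. Sci.}, 2002.
\bibitem[Kan82]{Kan82} R. Kannan. Circuit-size lower bounds and non-reducibility to sparse sets. \emph{Information and Control}, 1982.
\bibitem[KP24]{KP24} O. Korten and T. Pitassi. Strong vs.\ weak range avoidance and the linear ordering principle. \emph{FOCS}, 2024.
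\bibitem[KSY14]{KSY14} S. Kopparty, S. Saraf and S. Yekhanin. High-rate codes with sublinear-time decoding. \emph{J. ACM}, 2014.
\bibitem[Li24]{Li24} Z. Li. Symmetric exponential time requires near-maximum circuit size: simplified, truly uniform. \emph{STOC}, 2024.
\bibitem[Mei13]{Meir13} O. Meir. IP = PSPACE using error-correcting codes. \emph{SIAM J. Comput.}, 2013.
\bibitem[MW18]{MW18} C. Murray and R. Williams. Circuit lower bounds for nondeterministic quasi-polytime: an easy witness lemma for NP and NQP. \emph{STOC}, 2018.
\bibitem[RR20]{RR20} N. Ron-Zewi and R. Rothblum. Local proofs approaching the witness length. \emph{FOCS}, 2020.
\bibitem[RRR16]{RRR16} O. Reingold, G. Rothblum and R. Rothblum. Constant-round interactive proofs for delegating computation. \emph{STOC}, 2016.
\bibitem[RW26]{RW26} H. Ren and R. Williams. Near-maximum circuit lower bounds for exponential time with Merlin--Arthur queries. arXiv:2607.09963, 2026.
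\bibitem[San09]{San09} R. Santhanam. Circuit lower bounds for Merlin--Arthur classes. \emph{SIAM J. Comput.}, 2009.
\bibitem[SS96]{SS96} M. Sipser and D. Spielman. Expander codes. \emph{IEEE Trans. Inform. Theory}, 1996.
\bibitem[SW14]{SW14} R. Santhanam and R. Williams. On uniformity and circuit lower bounds. \emph{Computational Complexity}, 2014.
\bibitem[TV07]{TV07} L. Trevisan and S. Vadhan. Pseudorandomness and average-case complexity via uniform reductions. \emph{Computational Complexity}, 2007.
\bibitem[Uma03]{Uma03} C. Umans. Pseudo-random generators for all hardnesses. \emph{J. Comput. Syst. Sci.}, 2003.
\bibitem[WX26]{WX26} R. Williams and Z. Xi. Short non-interactive proofs for time-space computations. arXiv:2612.30022, 2026.
\end{thebibliography}

\end{document}
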